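\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[capitalize]{cleveref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{eg}[theo]{Example}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\alph*)}

\crefname{theo}{Theorem}{Theorems}
\crefname{prop}{Proposition}{Propositions}
\crefname{lem}{Lemma}{Lemmas}
\crefname{cor}{Corollary}{Corollaries}
\crefname{conj}{Conjecture}{Conjectures}
\crefname{eg}{Example}{Examples}
\crefname{equation}{}{}

\newcommand\kk{\Bbbk}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\FF{\mathbb{F}}
\newcommand\EE{\mathbb{E}}
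\newcommand\cO{\mathcal{O}}
\newcommand\tD{\widetilde{D}}
\newcommand\fg{\mathfrak{g}}
\newcommand\hg{\widehat{\mathfrak{g}}}
\newcommand\fz{\mathfrak{z}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fj{\mathfrak{j}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fW{\mathfrak{W}}
\newcommand\be{\mathbf{e}}
\newcommand\bfm{\mathbf{m}}
\newcommand\op{\mathrm{op}}
\newcommand\el[1]{\langle #1 \rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Prime ideals of $W_{1+\infty}$ and of the skein algebra of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the prime ideals in the universal enveloping algebras of the Lie algebra $\fW_{1+\infty}$ and of its trigonometric analogue. Those not generated by central elements form a single family, indexed by pairs of non-negative integers. We deduce that the trace of Khovanov's Heisenberg category is a simple algebra, and we obtain the prime spectrum of the HOMFLYPT skein algebra of the torus.
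\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Lie algebra $\fW_{1+\infty}$ is a central extension of the differential operators on the circle. Its quasifinite highest weight modules were described by Kac and Radul \cite{KR93}. Its enveloping algebra has since appeared in categorification, where one of its central reductions is the trace of Khovanov's Heisenberg category \cite{CLLS18}. Replacing differential operators by $q$-difference operators gives a trigonometric analogue. Morton and Samuelson \cite{MS17} identified the enveloping algebra of this analogue, at central charge zero, with the HOMFLYPT skein algebra of the torus.

A basic problem about an enveloping algebra is to find its prime ideals. For infinite-dimensional Lie algebras, two-sided ideals have mainly been studied in two settings. The first is that of locally finite Lie algebras, treated by Penkov and Petukhov \cite{PP15} building on work of Zhilinskii. The second is that of graded Lie algebras of linear growth. Here Petukhov and Sierra \cite{PS20} began the study of the positive Witt algebra, and Iyudu and Sierra \cite{IS20} proved that the central reductions of the enveloping algebra of the Virasoro algebra have just infinite Gelfand--Kirillov dimension. Biswal and Sierra \cite{BS21} proved that the central reductions at nonzero level are simple for affine Lie algebras. Cofinal families of ideals have recently been found for loop algebras \cite{PS26} and for the Witt algebra \cite{St26}. The Lie algebra $\fW_{1+\infty}$ belongs to neither setting and, to our knowledge, its prime ideals have not been determined.

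In this paper we solve this problem for $\fW_{1+\infty}$ and its trigonometric analogue. Let $D$ be the associative algebra of differential or $q$-difference operators, and let $U$ be the enveloping algebra of the corresponding centrally extended Lie algebra. For $r,s \ge 0$, there is a homomorphism
\[
  \pi_{r,s} \colon U \to D^{\otimes r} \otimes (D^\op)^{\otimes s}, \qquad
  a \mapsto a^{(1)} + \dots + a^{(r)} - a^{(r+1)} - \dots - a^{(r+s)}.
\]
Our main result (\cref{main}) is that \emph{every prime ideal of $U$ is either generated by central elements or is the kernel of a unique $\pi_{r,s}$}. We also find all inclusions among these kernels (\cref{incl}). It follows that a central reduction of $U(\fW_{1+\infty})$ is simple unless the central charge is zero and the identity operator acts by an integer. In the remaining case its nonzero primes form one infinite descending chain. The skein algebra of the torus has one such chain for each integer.

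The proof has three steps. First we show that every proper quotient of a central reduction is spanned by PBW monomials of bounded length (\cref{bounded}). This step applies to a large class of simple algebras in place of $D$, including all Weyl algebras. As in \cite{PS23}, we pass to Poisson primes and study a skew form of finite rank. Second, we compute annihilators of modules on which $D$ acts continuously. The action on such a module extends to infinite matrices over power series rings, an idea that goes back to \cite{KR93}, and we can then use a version of Garland's identity \cite{Gar78}. A prime quotient of $U$ does not come equipped with modules of this kind. In the third step we construct enough of them, using the conductor of the ring of supersymmetric polynomials.

We do not classify the ideals that are not semiprime. In particular, for the central reductions we prove the ascending chain condition only for semiprime ideals. The general case is discussed in \cref{sec:acc}.

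\subsection*{Conventions}

We work over a field $\kk$ of characteristic zero, and $\N = \{0,1,2,\dots\}$. Algebras are associative and unital, and ideals are two-sided. A subscript, as in $A_K$, denotes extension of scalars. We regard every algebra as a Lie algebra under the commutator. For a Lie algebra $\mathfrak{h}$, we write $U(\mathfrak{h})$ for its enveloping algebra, $U_{\le N}(\mathfrak{h})$ for the PBW filtration, and $S(\mathfrak{h})$ for the symmetric algebra with its usual Poisson bracket. The image of $a \in \mathfrak{h}$ in $U(\mathfrak{h})$ or $S(\mathfrak{h})$ is denoted $\el{a}$.

\section{Lie algebras of difference operators}

We begin by defining the two Lie algebras to be studied and the ideals that appear in the classification.

\subsection{Definition}

We treat the following two cases together:
\begin{itemize}
  \item the \emph{additive case}: $\cO = \kk[x]$ and $\sigma(x) = x-1$;
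  \item the \emph{multiplicative case}: $\cO = \kk[x^{\pm 1}]$ and $\sigma(x) = qx$, where $q \in \kk^\times$ is not a root of unity.
\end{itemize}
Let $D = \bigoplus_{m \in \Z} \cO z^m$ be the skew Laurent polynomial algebra, with $zf = \sigma(f) z$. In the additive case, $D$ is the algebra of differential operators on $\kk[z^{\pm 1}]$, with $x = z \frac{d}{dz}$. In the multiplicative case, $D$ is the quantum torus, and we let $\tr(a)$ be the coefficient of $x^0z^0$ in $a$. It is well known that $D$ is central simple. Every tensor product of copies of $D$ and $D^\op$ is an iterated skew Laurent polynomial algebra, and so remains a domain after any field extension.

Let $\fg = [D,D]$. Then $\fg = D$ in the additive case and $\fg = \ker \tr$ in the multiplicative case. In the additive case, let $\hg = \fW_{1+\infty} = \fg \oplus \kk C_z$ be the central extension with cocycle
\[
  \big(z^m f(x), z^n g(x)\big) \mapsto \delta_{m,-n} \sum_{j=-m}^{-1} f(j) g(j+m)\, C_z, \qquad m \ge 0.
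\]
In the multiplicative case, let $\hg = \fg \oplus \kk C_x \oplus \kk C_z$ be the central extension with cocycle
\[
  (a,b) \mapsto \tr(\partial_x(a) b)\, C_x + \tr(\partial_z(a) b)\, C_z,
\]
where $\partial_x$ and $\partial_z$ are the degree derivations. Whenever $C_y$ is defined, we have
\begin{equation} \label{heis}
  [\el{y^i}, \el{y^j}] = i \delta_{i,-j} \el{C_y}, \qquad i,j \ne 0.
\end{equation}
Let $\fz$ be the span of $1$ and $C_z$ in the additive case, and of $C_x$ and $C_z$ in the multiplicative case. It is central, and $\hg/\fz \cong D/\kk$. We set $U = U(\hg)$. For $\chi \in \fz^*$, the \emph{central reduction} $U_\chi$ is the quotient of $U$ by the relations $\el{c} = \chi(c)$, $c \in \fz$.

\subsection{Tensor homomorphisms}

Let $A$ be any algebra, and let $\Gamma^r(A) = (A^{\otimes r})^{\fS_r}$. This is a subalgebra of $A^{\otimes r}$, spanned by the elements $a^{\otimes r}$. For $r,s \in \N$, define an algebra homomorphism
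\[
  \pi_{r,s} \colon U(A) \to \Gamma^r(A) \otimes \Gamma^s(A^\op), \qquad
  \el{a} \mapsto \sum_{i=1}^{r} a^{(i)} - \sum_{i=r+1}^{r+s} a^{(i)},
\]
where $a^{(i)}$ is $a$ placed in the $i$-th tensor factor.

By a \emph{test algebra} we mean a finite-dimensional commutative local algebra $\kk \oplus \fm$. For $g \in 1 + A \otimes \fm$, put $[g] = \exp \el{\log g}$. The Baker--Campbell--Hausdorff formula gives $[gh] = [g][h]$, and
\begin{equation} \label{grouplike}
  \pi_{r,s}([g]) = g^{\otimes r} \otimes (g^{-1})^{\otimes s}.
\end{equation}
If $t_i^2 = 0$, then the coefficient of $t_1 \cdots t_n$ in $[(1+t_1a_1) \cdots (1+t_na_n)]$ is $\el{a_1} \cdots \el{a_n}$. Hence a linear map on $U(A)$ is determined by its values on the elements $[g]$.

\begin{defin}
Let $P_{r,s}$ be the kernel of the restriction of $\pi_{r,s}$ to $U(\fg) \subseteq U(D)$. We use the same notation for its preimage in $U$.
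\end{defin}

For example, $P_{0,0}$ is the augmentation ideal and $U/P_{r,0} \cong \Gamma^r(D)$.

\begin{prop} \label{incl}
The ideals $P_{r,s}$ are completely prime, and none is generated by elements of $S(\fz)$. We have $P_{r,s} \subseteq P_{r',s'}$ if and only if $(r',s') = (r-j,s-j)$ for some $j \ge 0$.
\end{prop}

\begin{proof}
The target of $\pi_{r,s}$ is a domain. The images of the elements $\el{x^j}$, $j \ge 1$, lie in $\cO^{\otimes (r+s)}$, and so are algebraically dependent. By the PBW theorem, these elements remain independent modulo any proper ideal generated by elements of $S(\fz)$.

Multiplying one factor $D$ with one factor $D^\op$ defines a linear map that sends $\pi_{r+1,s+1}([g])$ to $\pi_{r,s}([g]) \otimes 1$, by \cref{grouplike}. Thus $P_{r+1,s+1} \subseteq P_{r,s}$.

Conversely, suppose $P_{r,s} \subseteq P_{r',s'}$, and let $d = (r-s)-(r'-s')$. Fix $a \in \cO$. Put $b_j = \el{a^j}$ in the additive case and $b_j = \el{a^j - \tr(a^j)} + (r-s)\tr(a^j)$ in the multiplicative case. Let
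\[
  h(t) = \sum_{i} h_i t^i = \exp\Big( -\sum_{j \ge 1} b_j t^j/j \Big).
\]
The image of $h(t)$ under $\pi_{r,s}$ is $\prod_{i \le r} (1-a^{(i)}t) / \prod_{i>r}(1-a^{(i)}t)$. Over a field, a power series is a ratio of polynomials of degrees at most $r$ and $s$ if and only if the maximal minors of $(h_{i-j})_{i>r,\, 0 \le j \le s}$ vanish. So the image of $h(t)$ under $\pi_{r',s'}$ is also such a ratio. Taking $a=x$ gives $r' \le r$ and $s' \le s$.

In the additive case, $d=0$ because $\pi_{r,s}\el{1} = r-s$. In the multiplicative case, take $a = x+x^{-1}$ and consider the logarithmic derivative of $\pi_{r',s'}(h(t))$. We find that $d \sum_{j \ge 0} \tr(a^j)t^j = d(1-4t^2)^{-1/2}$ is a rational function. Hence $d=0$.
\end{proof}

\section{Ideals attached to simple algebras}

In this section, $A$ is a finitely generated, infinite-dimensional, central simple algebra such that $A_K$ is a domain for every field extension $K$ of $\kk$. Our aim is to prove the following.

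\begin{theo} \label{poisson}
Let $W \subseteq A$ be a finite-dimensional subspace not containing $1$, and let $J$ be a Poisson ideal of $S(A)$ with $J \cap S(W) \ne 0$. Then $S^n([A,A]) \subseteq J$ for all sufficiently large $n$.
\end{theo}

\subsection{Determinants}

\begin{lem} \label{detspan}
Let $M,e \ge 1$ and $n = Me$. The elements
\[
  \big( \det ( \el{b_i b'_j} )_{i,j=1}^M \big)^e, \qquad b_i, b'_j \in A,
\]
span $S^n(A)$.
\end{lem}

\begin{proof}
Identify $S^n(A)$ with $\Gamma^n(A)$ as vector spaces. Replacing each $b_i$ by $ab_i$ and each $b'_j$ by $b'_ja'$ multiplies the displayed element by $a^{\otimes n}$ on the left and by $a'^{\otimes n}$ on the right. Hence the span is an ideal of $\Gamma^n(A)$.

This ideal is nonzero. Indeed, let $\phi$ be a nonzero linear functional on $A$. The proper left ideal $\{b' : \phi(Ab')=0\}$ has infinite codimension, since $A$ has no nonzero finite-dimensional modules. So the form $\phi(bb')$ has infinite rank, and some determinant is nonzero at $\phi$.

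It remains to see that $\Gamma^n(A)$ is simple. The fixed ring of a finite group of outer automorphisms of a simple algebra of characteristic zero is simple \cite[Ch.~2]{Mon80}. Suppose a nontrivial permutation acted on $A^{\otimes n}$ as conjugation by a unit $u$. Then, for some $i \ne j$, we would have $u a^{(i)} = a^{(j)} u$ for all $a \in A$. Apply to the factors other than the $i$-th a linear functional sending $u$ to some $u_i \ne 0$. It follows that $u_iA$ lies in the finite-dimensional span of the $i$-th components of $u$. This is impossible, since $A$ is an infinite-dimensional domain.
\end{proof}

\subsection{A bound on ranks}

\begin{lem} \label{rank}
Let $W$ be as in \cref{poisson}. There is an integer $M$ with the following property. If $B$ is an algebra containing $A$ as a unital subalgebra, and $\fp$ is a prime Poisson ideal of $S(B)$ with $\fp \cap S(W) \ne 0$, then
\[
  \det \big( \el{[b_ib'_j,t]} \big)_{i,j=1}^M \in \fp \qquad \text{for all } b_i,b'_j,t \in B.
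\]
\end{lem}

\begin{proof}
We first make some choices that depend only on $W$. Let $K$ be a field extension and $0 \ne a \in W_K$. Since $1$ and $a$ are linearly independent, $(a \otimes 1 - 1 \otimes a)^2$ is a nonzero element of the simple algebra $A_K \otimes_K A_K^\op$. The elements of this algebra that act on $A_K$ with finite rank form a proper ideal, so $(\ad a)^2$ has infinite rank.

For a finite-dimensional subspace $V \subseteq A$, the condition $\dim (\ad a)^2(V_K) \le \dim W$ defines a closed subset of $\mathbb{P}(W)$. These subsets decrease as $V$ grows, and their intersection is empty. So one of them is empty, and we fix such a $V$. Let
\[
  W' = [W,[V,W]+W],
\]
and let $W''$ be the span of $W'W'$. By the density theorem, for each element of a basis of $W''$ there is an operator $y \mapsto \sum_{l=1}^{\ell} p_l y p'_l$, with $p_l,p'_l \in A$, sending that element to $1$ and the other basis elements to $0$. We may use the same $\ell$ for all of them. Put $M = 4 \ell \dim W + 1$.

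Now let $B$ and $\fp$ be given. Let $K$ be the fraction field of $S(B)/\fp$, and let $\tau \colon B_K \to K$ be the tautological $K$-linear functional. The identity $[ab,c] = [a,bc] + [b,ca]$ shows that
\[
  T = \{ a \in B_K : \tau([a,B_K]) = 0 \}
\]
is a subalgebra of $B_K$.

Choose a nonzero $f \in \fp \cap S(W)$ of minimal degree. Let $(w_i)$ be a basis of $W$, let $f_i \in K$ be the image of $\partial f/\partial \el{w_i}$, and put $a = \sum_i f_i w_i \in W_K$. By minimality, $a \ne 0$. Since $\{f,\el{y}\} \in \fp$, we have
\begin{equation} \label{conormal}
  \sum_i f_i\, \tau([w_i,y]) = 0 \qquad \text{for all } y \in B.
\end{equation}
Thus $a \in T$. For $b \in B$, let $\delta_b$ be the derivation of $K$ induced by $\{\el{b},-\}$. Applying $\delta_b$ to \cref{conormal} gives
\[
  \sum_i \delta_b(f_i)\, \tau([w_i,y]) + \tau([b,[a,y]]) = 0.
\]
Since $a \in T$, the last term equals $\tau([[b,a],y])$. So $[b,a] + \sum_i \delta_b(f_i) w_i \in T$, and therefore
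\begin{equation} \label{almost}
  [B_K,a] \subseteq T + W_K.
\end{equation}

By the choice of $V$, there is $b \in V_K$ with $[a,[b,a]] \notin [a,W_K]$. Choose $w \in W_K$ such that $a' = [b,a]+w$ lies in $T$, and let $c = [a,a']$. Then $0 \ne c \in W'_K$. For $y \in B_K$, \cref{almost} gives
\begin{align*}
  cy &= [a,a'y] - a'[a,y] \in T + W_K + a'W_K, \\
  yc &= [a,ya'] - [a,y]a' \in T + W_K + W_Ka'.
\end{align*}
So the subspaces $\{y : yc \in T\}$ and $\{y' : cy' \in T\}$ have codimension at most $2 \dim W$. For $y,y'$ in these subspaces we have $yc^2y' \in T$. Hence, for each $t$, the bilinear form $(y,y') \mapsto \tau([yc^2y',t])$ has rank at most $4 \dim W$.

Since $A_K$ is a domain, $c^2$ is a nonzero element of $W''_K$. So $\sum_l p_l c^2 p'_l$ is a nonzero scalar for one of the operators chosen above. It follows that the form $\tau([yy',t])$ has rank at most $4 \ell \dim W < M$.
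\end{proof}

\begin{proof}[Proof of \cref{poisson}]
Take $M$ as in \cref{rank}. Let $B$ be the free product of $A$ with the free algebra on $b_1,\dots,b_M,b'_1,\dots,b'_M,t$, and let $J_B$ be the Poisson ideal of $S(B)$ generated by $J$. In a commutative algebra of characteristic zero, the minimal primes over an ideal stable under a set of derivations are again stable \cite[3.3.2]{Dix96}. So \cref{rank} shows that $\det(\el{[b_ib'_j,t]})^e \in J_B$ for some $e \ge 1$.

Any homomorphism $B \to A$ that is the identity on $A$ sends $J_B$ into $J$. Thus $\det(\el{[b_ib'_j,t]})^e \in J$ for all $b_i,b'_j,t \in A$. Applying the linear map $a \mapsto [a,t]$ to \cref{detspan}, we get $S^{Me}([A,t]) \subseteq J$ for all $t \in A$.

Finally, if $t_1,\dots,t_d$ generate $A$, then the identity $[c,ab] = [ca,b]+[bc,a]$ gives $[A,A] = \sum_i [A,t_i]$. Hence $S^n([A,A]) \subseteq J$ for $n \ge dMe$.
\end{proof}

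\begin{cor} \label{bounded}
Suppose that $A = \kk + [A,A]$. Let $\mathfrak{h}$ be an extension of the Lie algebra $A/\kk$ by a central subspace $\mathfrak{c}$, and let $\chi \in \mathfrak{c}^*$. Then the quotient of $U(\mathfrak{h})/(\el{c}-\chi(c) : c \in \mathfrak{c})$ by any nonzero ideal is the image of $U_{\le N}(\mathfrak{h})$ for some $N$.
\end{cor}

\begin{proof}
The associated graded of the ideal is a nonzero Poisson ideal of $S(A/\kk)$. Apply \cref{poisson} to its preimage in $S(A)$.
\end{proof}

\section{Smooth modules}

We now return to the algebra $D$ and study the annihilators of a class of $\fg$-modules. Throughout this section, $K$ is an algebraically closed extension of $\kk$, and tensor products are taken over $K$.

\subsection{Weights}

\begin{defin}
A $\fg_K$-module $L$ is \emph{smooth} if, for all $v \in L$ and $m \in \Z$, there is a nonzero ideal $\fj$ of $\cO_K$ such that $\fg_K \cap \fj z^m$ kills $v$. It is \emph{$N$-bounded} if $U(\fg_K)$ and $U_{\le N}(\fg_K)$ have the same image in $\End_K(L)$.
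\end{defin}

Both properties pass to subquotients. Let $X$ be the set of maximal ideals of $\cO_K$, and define
\[
  \widetilde{\cO} = \varprojlim_{\fj \ne 0} \cO_K/\fj = \prod_{\xi \in X} \widehat{\cO}_\xi, \qquad
  \tD = \bigoplus_{m \in \Z} \widetilde{\cO} z^m.
\]
Each finite subset $Y \subseteq X$ gives an idempotent $e_Y = \sum_{\xi \in Y} e_\xi$ of $\widetilde{\cO}$. We let $\sigma$ act on $X$ so that $z e_\xi z^{-1} = e_{\sigma\xi}$. The resulting action of $\Z$ is free.

\begin{lem} \label{extend}
The action of $\fg_K$ on a smooth module $L$ extends uniquely to an action of the Lie algebra $\tD$ such that, for all $v$ and $m$, some $\fj \widetilde{\cO} z^m$ with $\fj \ne 0$ kills $v$. On any finite-dimensional subspace of $L$, each element of $U(\tD)$ agrees with an element of $U(\fg_K)$.
\end{lem}

\begin{proof}
The subspace $\fg_K \cap \cO_K z^m$ is dense in $\widetilde{\cO}z^m$. (In the multiplicative case, this uses the fact that $\tr$ vanishes on no nonzero ideal of $\cO_K$.) The map $a \mapsto \el{a}v$ is locally constant, and so it extends uniquely to a locally constant map on $\widetilde{\cO}z^m$.

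Let $a,b \in \tD$ be homogeneous in $z$, and let $v \in L$. Since the bracket is continuous, we can choose $a',b' \in \fg_K$ that act as $a,b$ on the vectors $v$, $\el{a}v$ and $\el{b}v$, and such that $[a',b']$ acts as $[a,b]$ on $v$. Hence the extension respects brackets. The last assertion follows by approximating the factors of a monomial one at a time.
\end{proof}

Suppose $Y$ is finite and $\sigma^mY \cap Y = \varnothing$. Then
\begin{equation} \label{triple}
  e_Yz^{-m}, \qquad e_Y - e_{\sigma^mY}, \qquad z^me_Y
\end{equation}
is an $\mathfrak{sl}_2$-triple in $\tD$.

By a \emph{weight} we mean a finitely supported function $\tau \colon X \to \Z$, which we also write as a formal sum of points. Its \emph{type} is $(r,s)$, where $r$ is the sum of its positive values and $-s$ is the sum of its negative values. Let $L_\tau$ be the subspace of $L$ on which each $\el{e_\xi}$ acts by $\tau(\xi)$.

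\begin{lem} \label{weights}
Let $L$ be smooth and $N$-bounded. Under each triple \cref{triple}, $L$ is a direct sum of modules of dimension at most $N+1$. Moreover, $L = \bigoplus_\tau L_\tau$. If $L_\tau \ne 0$ and $\tau$ has type $(r,s)$, then $r,s \le N$, and $\el{1}$ acts on $L_\tau$ by $r-s$.
\end{lem}

\begin{proof}
The operator $\ad e_Y$ is diagonalizable on $\tD$, with eigenvalues in $\{0,\pm 1\}$. So $\Omega = \prod_{j=-N}^N (\ad\el{e_Y} - j)$ kills $U_{\le N}(\tD)$. For $u \in U(\tD)$ and $v \in L$, the vector $\Omega(u)v$ depends only on the restriction of $u$ to a finite-dimensional subspace. It is therefore zero, by \cref{extend} and boundedness. The elements $\el{e_Yz^{-m}}^{N+1}$ and $\el{z^me_Y}^{N+1}$ are eigenvectors of $\Omega$ with nonzero eigenvalues, so they act as zero. This gives the first assertion.

A given vector is killed by $\el{e_{\sigma^mY}}$ for large $m$. Hence $\el{e_Y}$ is diagonalizable, with integer eigenvalues of absolute value at most $N$. A given vector is also killed by all but finitely many $\el{e_\xi}$, and by $\el{1-e_Y}$ for all sufficiently large $Y$. The remaining assertions follow.
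\end{proof}

Note that $e_\eta \tD e_\xi$ maps $L_\tau$ to $L_{\tau+\eta-\xi}$. We say that a smooth $N$-bounded module has \emph{top type} $(r,s)$ if it has a weight of type $(r,s)$ and each of its weights has type $(r-j,s-j)$ for some $j \ge 0$. By \cref{weights}, a smooth $N$-bounded module is the direct sum of the eigenspaces of the central element $\el{1}$, and each nonzero eigenspace has a top type.

\begin{eg} \label{tensor}
Choose $\kk$-rational points $\xi_1,\dots,\xi_{r+s}$ in distinct $\sigma$-orbits, viewed as maximal ideals of $\cO$. Form the following tensor product over $\kk$:
\[
  V_{r,s} = \bigotimes_{i \le r} D/D\xi_i \otimes \bigotimes_{i>r} D/\xi_iD.
\]
This is a faithful module over the simple algebra $D^{\otimes r} \otimes (D^\op)^{\otimes s}$, so its annihilator in $U(\fg)$ is $P_{r,s}$. After extension of scalars to $K$ it is smooth, and all of its weights have type $(r,s)$. The elements $e_\xi z^m$, with $\xi$ in the orbit of $\xi_i$, span a copy of $\mathfrak{gl}_\infty$. This copy acts on the $i$-th factor by the natural or conatural representation, and on the other factors by zero. By \cref{extend}, $V_{r,s}$ is a simple $\fg$-module. Hence $P_{r,s}$ is primitive.
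\end{eg}

\subsection{Matrix coefficients}

Let $L$ have top type $(r,s)$, and let $Y_+$ and $Y_-$ be disjoint finite subsets of $X$. Put
\[
  e_\pm = e_{Y_\pm}, \qquad e_0 = 1-e_+-e_-, \qquad B_\pm = e_\pm \tD e_\pm, \qquad \be = e_+^{\otimes r} \otimes e_-^{\otimes s}.
\]
The eigenvalues of $\el{e_+-e_-}$ on $L$ are at most $r+s$. Let $L^\flat$ be the eigenspace for $r+s$, and let $\pr$ be the projection onto it along the other eigenspaces. On $L^\flat$, we have $\el{e_+} = r$ and $\el{e_-} = -s$, and every weight vanishes outside $Y_+ \cup Y_-$.

\begin{prop} \label{coeff}
There is an algebra homomorphism $\Theta \colon \Gamma^r(B_+) \otimes \Gamma^s(B_-^\op) \to \End_K(L^\flat)$ such that
\[
  \pr(uv) = \Theta\big(\be\, \pi_{r,s}(u)\, \be\big)v \qquad \text{for all } u \in U(\tD),\ v \in L^\flat.
\]
\end{prop}

\begin{proof}
We first check that $e_0\tD e_0$, which preserves $L^\flat$, acts on it by zero. By smoothness, it is enough to consider $e_\eta \tD e_\xi$ for $\xi,\eta \notin Y_+ \cup Y_-$. If $\xi \ne \eta$, this space acts by zero for weight reasons. If $f \in \widehat{\cO}_\xi$ and $m$ is large, it follows that $f - \sigma^m(f) = [fz^{-m},z^me_\xi]$ acts by zero. Since $\sigma^m(f)$ kills any given vector for large $m$, the element $f$ acts by zero.

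Write elements of $\tD$ as block matrices with respect to $e_+,e_0,e_-$, in this order. Strictly upper triangular matrices raise the eigenvalue of $\el{e_+-e_-}$, so they kill $L^\flat$. Similarly, strictly lower triangular matrices map $L$ into the kernel of $\pr$. Over a test algebra, every $g \in 1 + \tD \otimes \fm$ has a Gauss decomposition
\[
  g = n^- (g_+ + g_0 + g_-)\, n^+, \qquad \text{with} \quad g_+ = e_+ge_+, \quad g_-^{-1} = e_-g^{-1}e_-.
\]
Here $n^-$ and $n^+$ are lower and upper unitriangular. Writing $[g_\pm]$ for $[g_\pm + 1 - e_\pm]$, we obtain
\begin{equation} \label{gauss}
  \pr([g]v) = [g_+][g_-]v, \qquad v \in L^\flat.
\end{equation}

For $a \in B_+$, write $[e_+ + ta] = \sum_j t^j\gamma_j(a)$, where $\gamma_j$ is a homogeneous polynomial map of degree $j$. Choose $m$ with $\sigma^mY_+$ disjoint from $Y_+ \cup Y_-$, and let $b = az^{-m}$ and $c = z^me_+$. Then $b^2=c^2=0$ and $bc=a$. Applying \cref{gauss} to $g = (1+t_1b)(1+t_2c)$ gives
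\[
  \gamma_j(a)v = \frac{1}{j!^2}\pr\big(\el{b}^j\el{c}^jv\big), \qquad v \in L^\flat.
\]
Now $\el{e_{\sigma^mY_+}}$ acts on $\el{c}^jv$ by $j$, so this vector is zero for $j>r$. Thus $g_+ \mapsto [g_+]|_{L^\flat}$ is the Taylor expansion at $e_+$ of a polynomial map $B_+ \to \End_K(L^\flat)$. This map is multiplicative, and it is homogeneous of degree $r$ because $\el{e_+}$ acts by $r$. It therefore has the form $g_+ \mapsto \theta_+(g_+^{\otimes r})$ for an algebra homomorphism $\theta_+$ on $\Gamma^r(B_+)$.

For $a \in B_-$, take $b = az^{-m}$ and $c = z^me_-$ with $m$ large, and apply \cref{gauss} to $g = (1-t_2c)(1-t_1b)$. Then $g_-^{-1} = e_- + t_1t_2a$. Since $\el{e_{\sigma^mY_-}}$ acts on $\el{b}^jv$ by $-j$, this vector is zero for $j>s$. As before, $[g_-]|_{L^\flat} = \theta_-((g_-^{-1})^{\otimes s})$ for an algebra homomorphism $\theta_-$ on $\Gamma^s(B_-^\op)$.

The images of $\theta_+$ and $\theta_-$ commute, and so together they define $\Theta$. By \cref{grouplike,gauss}, the stated formula holds for all $u=[g]$, and hence for all $u$.
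\end{proof}

\subsection{Annihilators}

\begin{cor} \label{lower}
Let $L$ have top type $(r,s)$, and let $L'$ be the submodule generated by the weight spaces of type $(r,s)$. Then neither $L/L'$ nor $P_{r,s}L'$ has a weight of type $(r,s)$.
\end{cor}

\begin{proof}
The assertion about $L/L'$ is clear. The submodule $P_{r,s}L'$ is spanned by vectors $uv$ with $u \in P_{r,s}$ and $v \in L_\tau$, where $\tau$ has type $(r,s)$. Suppose such a vector has a nonzero component in $L_\mu$, with $\mu$ of type $(r,s)$.

Let $Y$ be the support of $\mu$, and choose $m$ such that $\sigma^mY$ meets neither $Y$ nor the support of $\tau$. By \cref{weights}, the Weyl group element of the triple \cref{triple} acts on $L$ as some $w \in U(\tD)$. It permutes the weight spaces, and it maps $L_\mu$ bijectively to $L_{\sigma^m\mu}$. Let $Y_+$ and $Y_-$ be the sets on which $\tau+\sigma^m\mu$ is positive and negative. Then $v \in L^\flat$ and $\pr(wuv) \ne 0$. Since $\pi_{r,s}(wu)=0$, this contradicts \cref{coeff}.
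\end{proof}

\begin{cor} \label{upper}
If $L$ has top type $(r,s)$, then its annihilator in $U(\fg)$ is contained in $P_{r,s}$.
\end{cor}

\begin{proof}
Let $n=r+s$, and let $\epsilon_i = 1$ for $i \le r$ and $\epsilon_i=-1$ for $i>r$. Suppose $u \in U(\fg)$ kills $L$. Identifying $D^\op$ with $D$ as a vector space, write
\[
  \pi_{r,s}(u) = \sum_{\bfm \in \Z^n} f_\bfm \cdot (z^{m_1} \otimes \dots \otimes z^{m_n}), \qquad f_\bfm \in \cO_K^{\otimes n},
\]
where only terms with all $|m_i| \le d$ occur. Let $\tau = \sum_i \epsilon_i\xi_i$ be a weight of $L$ of type $(r,s)$. For each $i$, choose an infinite subset $X_i$ of the orbit of $\xi_i$, avoiding the support of $\tau$, in such a way that $\sigma^jX_i \cap X_l = \varnothing$ for $i \ne l$ and $|j| \le 3d$. The product of the $X_i$ is Zariski dense. So it suffices to show that $f_\bfm(\eta)=0$ for each $\eta$ in this product.

The weight $\nu = \sum_i \epsilon_i\eta_i$ occurs in $L$. Indeed, by \cref{weights}, the triple \cref{triple} joining $\xi_i$ to $\eta_i$ lets us replace $\epsilon_i\xi_i$ by $\epsilon_i\eta_i$, for one index $i$ at a time.

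Let $Y_i = \{\sigma^j\eta_i : |j| \le d\}$ and $B_i = e_{Y_i}\tD e_{Y_i}$. We use \cref{coeff} with $Y_+ = \bigcup_{i \le r}Y_i$ and $Y_- = \bigcup_{i>r}Y_i$. Put
\[
  B = B_1 \otimes \dots \otimes B_r \otimes B_{r+1}^\op \otimes \dots \otimes B_n^\op.
\]
Since $B_iB_l=0$ for $i \ne l$, summing over $\fS_r \times \fS_s$ defines a multiplicative map $\iota \colon B \to \Gamma^r(B_+) \otimes \Gamma^s(B_-^\op)$. Moreover, $\iota(b_1 \otimes \dots \otimes b_n) = \be\,\pi_{r,s}(\prod_i \epsilon_i\el{b_i})\,\be$, so that
\begin{equation} \label{iota}
  \Theta\iota(b_1 \otimes \dots \otimes b_n) = \prod_i \epsilon_i\el{b_i} \quad \text{on } L^\flat.
\end{equation}
We have $e_{Y_i}z^me_{Y_l}=0$ for $i \ne l$ and $|m| \le d$. Hence
\[
  \iota\big(1_B\,\pi_{r,s}(u)\,1_B\big) = \iota(1_B)\,\pi_{r,s}(u)\,\iota(1_B),
\]
and so $1_B\,\pi_{r,s}(u)\,1_B$ lies in the ideal $\ker(\Theta\iota)$ of $B$. Multiply its $i$-th factor, inside $\tD$, by $e_{\eta_i}$ on the left and by $z^{-m_i}e_{\eta_i}$ on the right. We find that $f_\bfm e_\eta \in \ker(\Theta\iota)$, where $e_\eta = e_{\eta_1} \otimes \dots \otimes e_{\eta_n}$.

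By \cref{iota}, the map $f \mapsto \Theta\iota(fe_\eta)$ makes $L_\nu$ a module over $\cO_K^{\otimes n}$, in which $h^{(i)}$ acts as $\epsilon_i\el{he_{\eta_i}}$. By smoothness, each vector is killed by a power of the maximal ideal of $\eta$. Since $L_\nu \ne 0$ and $f_\bfm$ acts as zero, we conclude that $f_\bfm(\eta)=0$.
\end{proof}

\section{The prime spectrum}

We can now state the classification.

\begin{theo} \label{main}
In both the additive and the multiplicative case, the following is a complete list, without repetition, of the prime ideals of $U$:
\begin{enumerate}
  \item the ideals $U\fp$, where $\fp$ is a prime ideal of the polynomial ring $S(\fz)$;
  \item the ideals $P_{r,s}$, where $r,s \in \N$.
\end{enumerate}
All of these ideals are completely prime, and the ideals $P_{r,s}$ are primitive.
\end{theo}

The algebra $U/U\fp$ has a filtration whose associated graded is the domain $(S(\fz)/\fp) \otimes S(D/\kk)$. So, in view of \cref{incl,tensor}, it only remains to prove that the list is complete. Until the end of the proof, we fix a prime ideal $P$ of $U$ that is not of the form (a).

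\subsection{Reduction to central charge zero}

Let $\FF$ be the extended centroid of $U/P$, and let $Q = (U/P)\FF$ be its central closure. We use the following results of Martindale \cite{Mar69}. The ring $\FF$ is a field containing the center of $U/P$, the $\FF$-algebra $Q$ is prime, and, for $a_i,b_i \in Q$,
\begin{equation} \label{mart}
  \sum_i a_i y b_i = 0 \text{ for all } y \in Q \quad \implies \quad \sum_i a_i \otimes b_i = 0 \text{ in } Q \otimes_\FF Q.
\end{equation}

The space $\fz$ acts on $Q$ through a map $\chi \colon \fz \to \FF$, so $Q$ is a quotient of the corresponding central reduction of $U(\hg_\FF)$. It is a proper quotient, since otherwise the PBW theorem would give $P = U(P \cap S(\fz))$. By \cref{bounded}, applied to $D_\FF$, we can fix $N$ such that $Q$ is the image of $U_{\le N}(\hg_\FF)$.

For $n \in \N$, let $\fa_n$ be the kernel of the homomorphism
\begin{equation} \label{super}
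  \kk[p_1,p_2,\dots] \to \kk[\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n], \qquad
  p_j \mapsto \sum_{i=1}^n (\alpha_i^j - \beta_i^j).
\end{equation}
These ideals are nonzero and decrease with $n$. For $y \in D$, the left and right multiplications by $y$ in the factors of $D^{\otimes n}$ commute. Therefore
\begin{equation} \label{adzero}
  F(\ad y,\ad y^2,\dots) = 0 \text{ on } D^{\otimes n}, \qquad \text{for } F \in \fa_N,\ n \le N.
\end{equation}

\begin{lem} \label{level}
The ideal $P$ contains $\el{C_y}$ whenever $C_y$ is defined.
\end{lem}

\begin{proof}
Let $0 \ne F \in \fa_N$. By \cref{adzero}, $F(\ad\el{y},\ad\el{y^2},\dots)$ lowers the PBW filtration of $Q$. So its $(N+1)$-st power is zero on $Q$.

Suppose $\chi(C_y) \ne 0$. By \cref{heis}, the elements $\el{y^j}$, $j \ne 0$, satisfy the relations of a Weyl algebra of infinite rank. This algebra is simple, so it embeds in $Q$. On the polynomial subalgebra generated by the $\el{y^{-j}}$, $j \ge 1$, the operators $\ad\el{y^j}$ are nonzero multiples of the partial derivatives. They are thus algebraically independent, a contradiction.
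\end{proof}

From now on, we regard $P$ as an ideal of $U(\fg)$.

\subsection{A faithful module}

Let $R$ be a commutative algebra and let $M$ be a $U(\fg) \otimes R$-module. We call $v \in M$ \emph{$R$-smooth} if, for each $m \in \Z$, there is a monic $G_m \in R[x]$ such that $\fg_R \cap G_m\cO_Rz^m$ kills $v$. The $R$-smooth vectors form a submodule. Indeed, we have
\[
  [fz^m,gz^l] = \big(f\sigma^m(g) - g\sigma^l(f)\big)z^{m+l},
\]
so $\el{gz^l}v$ is killed by every $fz^m \in \fg_R$ with $f$ divisible by $G_mG_{m+l}\sigma^{-l}(G_{m+l})$.

\begin{lem} \label{degzero}
Suppose that $H \in R[x]$ is monic and that $H\cO_Rz^mH$ kills $v$ for all $m \ne 0$. Then $v$ is $R$-smooth.
\end{lem}

\begin{proof}
Only the case $m=0$ needs attention. Let $G=H^2$ and $d = \deg G$. In the multiplicative case, extend the action to $D = \kk \oplus \fg$ by letting $1$ act as zero. For $h \in \cO_R$, put $\lambda(h) = \el{Gh}v$. For $m \ne 0$, the vector $v$ is killed by
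\[
  [Hfz^{-m}H,\,Hz^mH] = G\sigma^{-m}(G)f - G\sigma^m(Gf).
\]
Thus
\begin{equation} \label{shift}
  \lambda(\sigma^m(Gf)) = \lambda(\sigma^{-m}(G)f) \qquad \text{for all } f \in \cO_R,\ m \ne 0.
\end{equation}

In the additive case, both sides of \cref{shift} are polynomial in $m$, and the right-hand side has degree at most $d$. So $\lambda$ kills the $(d+1)$-st derivative of $Gf$. Since $G$ is monic, these derivatives exhaust $R[x]$. Hence $\lambda=0$.

In the multiplicative case, both sides are combinations of the linearly independent functions $m \mapsto q^{mj}$. Take $f = x^{-d}h$ and compare the coefficients of $q^{-md}$. This gives $\lambda(h) = \tr(Gh)\lambda(x^{-d})$. Hence $\lambda(h)=0$ whenever $Gh \in \fg_R$.
\end{proof}

\begin{prop} \label{faithful}
There are a field extension $\EE$ of $\FF$, a polynomial ring $R$ in finitely many variables over $\EE$, and a $Q \otimes_\FF R$-module $M$, such that every vector of $M$ is $R$-smooth and the annihilator of $M$ in $U(\fg)$ is $P$.
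\end{prop}

\begin{proof}
Let $Z$ be the commutative $\FF$-subalgebra of $Q$ generated by the $\el{x^j}$, $j \ge 1$. Under the adjoint action, $Q$ is a quotient of $\bigoplus_{n \le N}\fg_\FF^{\otimes n}$. By \cref{adzero,mart}, every $F \in \fa_N$ therefore vanishes at the elements $\el{x^j} \otimes 1 - 1 \otimes \el{x^j}$ of $Z \otimes_\FF Z$. Choose a homomorphism from $Z$ to a field extension $\EE$ of $\FF$, and let $c_j$ be the image of $\el{x^j}$. Then the homomorphism
\[
  \phi \colon \EE[p_1,p_2,\dots] \to Q_\EE = Q \otimes_\FF \EE, \qquad p_j \mapsto \el{x^j} - c_j,
\]
kills $\fa_N$. Let $n \ge 0$ be minimal such that $\phi(\fa_n)=0$.

We now work over $\EE$. Let $\Lambda_n$ be the image of \cref{super}, and put
\[
  R_n = \EE[\alpha_1,\dots,\alpha_n,\beta_1,\dots,\beta_n]^{\fS_n \times \fS_n}, \qquad
  \Delta_n = \prod_{i,j=1}^n (\alpha_i-\beta_j).
\]
By Stembridge's theorem \cite{Ste85}, $\Lambda_n$ consists of the elements of $R_n$ that become independent of $t$ upon setting $\alpha_n=\beta_n=t$. Hence $\Delta_nR_n \subseteq \Lambda_n$ and, for $n \ge 1$, this ideal is the image of $\fa_{n-1}$. So $\phi$ factors through $\Lambda_n$, and $\phi(\Delta_nR_n) \ne 0$. (When $n=0$, we have $\Delta_0R_0 = \EE$.)

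Let $R=R_n$, and consider the nonzero map of left $Q_\EE$-modules
\[
  \mu \colon Q_\EE \otimes_\EE R \to Q_\EE, \qquad y \otimes \rho \mapsto y\,\phi(\Delta_n\rho).
\]
Let $M$ be the quotient of $Q_\EE \otimes_\EE R$ by the largest $R$-submodule contained in $\ker\mu$. It is a $Q \otimes_\FF R$-module, generated by the image $v$ of $1 \otimes 1$. Since $Q_\EE$ is free over $Q$, some nonzero left ideal of $Q$ is a quotient of $M$. As $Q$ is prime, the annihilator of $M$ in $U(\fg)$ is $P$.

It remains to show that $v$ is $R$-smooth. Fix $m \ne 0$, and write $\alpha = \alpha_{n+1}$ and $\beta = \beta_{n+1}$. For $a \in \cO z^m$, define a linear map
\[
  \Psi_a \colon \Lambda_n[\alpha,\beta] \to Q_\EE, \qquad \Psi_a(\rho\,\alpha^i\beta^j) = \el{x^iax^j}\,\phi(\rho).
\]
The commutation relations give $\phi(p_j)\Psi_a(f) = \Psi_a((p_j+\alpha^j-\beta^j)f)$. So, for any polynomial $F$ in the $p_j$, the element $\phi(F)\el{a}$ is the value of $\Psi_a$ on the image of $F$ in $\Lambda_{n+1} \subseteq \Lambda_n[\alpha,\beta]$. Taking $F \in \fa_n$, we see that $\Psi_a$ kills $\Delta_{n+1}R_{n+1}$. Replacing $a$ by $x^iax^j$, we see that it kills
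\[
  \Delta_{n+1}R_{n+1}[\alpha,\beta] = \Delta_{n+1}R[\alpha,\beta].
\]
Let $H(x) = \prod_{i=1}^n (x-\alpha_i)(x-\beta_i) \in R[x]$. Then $\Delta_{n+1}$ divides $\Delta_n(\alpha-\beta)H(\alpha)H(\beta)$ in $R[\alpha,\beta]$. Therefore
\[
  \Psi_a\big(\Delta_n\,\rho\,(\alpha-\beta)H(\alpha)H(\beta)\big) = 0 \qquad \text{for all } \rho \in R.
\]
By the definition of $M$, this says that $\el{H[x,a]H}v=0$. Finally, $x-\sigma^m(x)$ is a unit of $\cO$, so $[x,\cO z^m] = \cO z^m$. The result now follows from \cref{degzero}.
\end{proof}

\begin{proof}[Proof of \cref{main}]
Call a module \emph{admissible} if it is a smooth $N$-bounded $\fg_K$-module killed by $P$, for some algebraically closed $K$. Let $\Sigma$ be the set of top types of admissible modules. It is finite by \cref{weights}. Put
\[
  J = \bigcap_{(r,s) \in \Sigma} P_{r,s},
\]
with $J = U(\fg)$ if $\Sigma$ is empty. By \cref{lower} and induction on $j = \min(r,s)$, an admissible module of top type $(r,s)$ is killed by the $(2^{j+1}-1)$-st power of $J$. Hence every admissible module is killed by $J^\ell$, where $\ell = 2^{N+1}$.

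Let $R$ and $M$ be as in \cref{faithful}. For $-1 \le d \le \dim R$, let $M_d$ be the submodule of vectors whose support over $R$ has dimension at most $d$. Then $M_{d-1}$ is the kernel of
\[
  M_d \to \prod_{\fq} (M_d)_\fq,
\]
where $\fq$ runs over the primes of $R$ with $\dim R/\fq = d$. Each vector of $(M_d)_\fq$ is killed by a power of $\fq$, so $(M_d)_\fq$ is a module over the completion of $R_\fq$. By Cohen's structure theorem, this completion has a coefficient field $\kappa$ containing $\EE$. Let $K$ be an algebraic closure of $\kappa$, and let $L = (M_d)_\fq \otimes_\kappa K$.

We claim that $L$ is admissible. It is a module over $Q \otimes_\FF K$, so only smoothness is in question. Let $v \in (M_d)_\fq$ be killed by $\fq^e$, and let $R' = R_\fq/\fq^eR_\fq$. For each $m$, there is a monic $G \in R[x]$ such that $\fg_R \cap G\cO_Rz^m$ kills $v$. Then $\fg_{R'} \cap G\cO_{R'}z^m$ also kills $v$. (In the multiplicative case with $m=0$, we use here that $\tr \colon G\cO_R \to R$ is split surjective.) If $\bar{G} \in \kappa[x]$ is the reduction of $G$ modulo $\fq$, then $(\bar{G}-G)^e = 0$ in $R'[x]$. So $G$ divides $\bar{G}^e$ there, and $\fg_\kappa \cap \bar{G}^e\cO_\kappa z^m$ kills $v$. This proves the claim.

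It follows that $J^\ell M_d \subseteq M_{d-1}$ for all $d$. So a power of $J$ kills $M$, and hence lies in $P$. Since $P$ is prime, $P_{r,s} \subseteq P$ for some $(r,s) \in \Sigma$. The reverse inclusion holds by \cref{upper}.
\end{proof}

\subsection{Special cases}

Since maximal ideals are prime, the next result is immediate from \cref{main,incl}.

\begin{cor} \label{simple}
Let $\chi \in \fz^*$.
\begin{enumerate}
  \item In the additive case, $U_\chi$ is simple if and only if $\chi(C_z) \ne 0$ or $\chi(1) \notin \Z$. Otherwise, its nonzero prime ideals are the images of the $P_{r,s}$ with $r-s=\chi(1)$, and they form an infinite descending chain.
  \item In the multiplicative case, $U_\chi$ is simple if and only if $\chi \ne 0$. The nonzero prime ideals of $U_0 = U(\fg)$ are the $P_{r,s}$, $r,s \in \N$. Its simple quotients are the algebras $\Gamma^r(D)$ and $\Gamma^s(D^\op)$.
\end{enumerate}
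\end{cor}

\begin{eg}[The Heisenberg category]
Let $\kk = \mathbb{C}$. By \cite[Th.~1]{CLLS18}, the trace of Khovanov's Heisenberg category is isomorphic to a central reduction of $U(\fW_{1+\infty})$ at nonzero central charge. It is therefore a simple algebra. In particular, each of its nonzero modules is faithful.
\end{eg}

\begin{eg}[The skein algebra of the torus]
Suppose the HOMFLYPT parameters $\mathsf{s},\mathsf{v}$ lie in $\kk^\times$ and that $\mathsf{s}$ is not a root of unity. By \cite{MS17}, the skein algebra of the torus has a presentation with generators $\mathsf{P}_{\mathbf{a}}$, $\mathbf{a} \in \Z^2 \setminus \{0\}$, and relations
\[
  [\mathsf{P}_{\mathbf{a}},\mathsf{P}_{\mathbf{b}}] = \big(\mathsf{s}^{\det(\mathbf{a},\mathbf{b})} - \mathsf{s}^{-\det(\mathbf{a},\mathbf{b})}\big)\mathsf{P}_{\mathbf{a}+\mathbf{b}}.
\]
Taking $q = \mathsf{s}^{-2}$ and $\mathsf{P}_{(i,j)} = \mathsf{s}^{-ij}\el{x^iz^j}$ identifies it with $U(\fg)$. Its prime spectrum thus consists of the zero ideal and, for each $c \in \Z$, the chain of ideals $P_{r,s}$ with $r-s=c$.
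\end{eg}

\section{Comments on the ascending chain condition\label{sec:acc}}

We finish with what our results say about arbitrary ideals. Petukhov and Sierra conjectured in \cite{PS20} that the ideals of the enveloping algebra of the positive Witt algebra satisfy the ascending chain condition, and they showed in \cite{PS26} that the corresponding statement fails for loop algebras. For the algebras considered here, we have the following.

\begin{cor}
A nonzero ideal of $U_\chi$ is contained in only finitely many prime ideals. Consequently, every nonzero proper semiprime ideal of $U_\chi$ is a finite intersection of images of the ideals $P_{r,s}$, and the semiprime ideals of $U_\chi$ satisfy the ascending chain condition.
\end{cor}

\begin{proof}
Let $I$ be a nonzero ideal, and take $N$ as in \cref{bounded}. If $I$ is contained in the image of $P_{r,s}$, then the module $V_{r,s}$ of \cref{tensor} is $N$-bounded. Hence $r,s \le N$, by \cref{weights}. Now apply \cref{main}.
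\end{proof}

We have not proved the corresponding statement for all ideals.

\begin{conj} \label{acc}
For every $\chi$, the ideals of $U_\chi$ satisfy the ascending chain condition.
\end{conj}

By \cref{simple}, \cref{acc} holds at every nonzero central charge. In the remaining cases, \cref{poisson} shows that the associated graded of a nonzero ideal contains $S^n(D/\kk)$ for all large $n$. So it would be enough to prove that each $S^n(D/\kk)$ is a noetherian module for the adjoint action of $D$.

\begin{thebibliography}{CLLS18}

\bibitem[BS21]{BS21}
R.~Biswal and S.~J. Sierra.
\newblock Ideals in enveloping algebras of affine Kac--Moody algebras.
\newblock arXiv:2112.08334.

\bibitem[CLLS18]{CLLS18}
S.~Cautis, A.~D. Lauda, A.~M. Licata, and J.~Sussan.
\newblock W-algebras from Heisenberg categories.
\newblock {\em J. Inst. Math. Jussieu}, 17(5):981--1017, 2018.

\bibitem[Dix96]{Dix96}
J.~Dixmier.
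\newblock {\em Enveloping algebras}, volume~11 of {\em Graduate Studies in Mathematics}.
\newblock American Mathematical Society, 1996.

\bibitem[Gar78]{Gar78}
H.~Garland.
\newblock The arithmetic theory of loop algebras.
\newblock {\em J. Algebra}, 53(2):480--551, 1978.

\bibitem[IS20]{IS20}
N.~K. Iyudu and S.~J. Sierra.
\newblock Enveloping algebras with just infinite Gelfand--Kirillov dimension.
\newblock {\em Ark. Mat.}, 58, 2020.
\newblock arXiv:1905.07507.

\bibitem[KR93]{KR93}
V.~Kac and A.~Radul.
\newblock Quasifinite highest weight modules over the Lie algebra of differential operators on the circle.
\newblock {\em Comm. Math. Phys.}, 157(3):429--457, 1993.

\bibitem[Mar69]{Mar69}
W.~S. Martindale, III.
\newblock Prime rings satisfying a generalized polynomial identity.
\newblock {\em J. Algebra}, 12:576--584, 1969.

\bibitem[Mon80]{Mon80}
S.~Montgomery.
\newblock {\em Fixed rings of finite automorphism groups of associative rings}, volume 818 of {\em Lecture Notes in Mathematics}.
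\newblock Springer, 1980.

\bibitem[MS17]{MS17}
H.~Morton and P.~Samuelson.
\newblock The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra.
\newblock {\em Duke Math. J.}, 166(5):801--854, 2017.

\bibitem[PP15]{PP15}
I.~Penkov and A.~Petukhov.
\newblock On ideals in the enveloping algebra of a locally simple Lie algebra.
\newblock {\em Int. Math. Res. Not. IMRN}, 2015.

\bibitem[PS20]{PS20}
A.~V. Petukhov and S.~J. Sierra.
\newblock Ideals in the enveloping algebra of the positive Witt algebra.
\newblock {\em Algebr. Represent. Theory}, 23, 2020.
\newblock arXiv:1710.10029.

\bibitem[PS23]{PS23}
A.~V. Petukhov and S.~J. Sierra.
\newblock The Poisson spectrum of the symmetric algebra of the Virasoro algebra.
\newblock {\em Compos. Math.}, 159, 2023.

\bibitem[PS26]{PS26}
A.~V. Petukhov and S.~J. Sierra.
\newblock Ideals in enveloping algebras of loop algebras.
\newblock arXiv:2610.22040.

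\bibitem[St26]{St26}
Standard identities and two-sided ideals in the enveloping algebra of the Witt algebra.
\newblock Preprint, arXiv:2612.12139.

\bibitem[Ste85]{Ste85}
J.~R. Stembridge.
\newblock A characterization of supersymmetric polynomials.
\newblock {\em J. Algebra}, 95(2):439--444, 1985.

\end{thebibliography}

\end{document}
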